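\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{parskip}
\usepackage{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\declaretheorem[name=Definition,sibling=theorem,style=definition]{definition}
\declaretheorem[name=Remark,sibling=theorem,style=definition]{remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\wO}{\widetilde O}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\sort}{\mathsf{sort}}
\newcommand{\block}{\mathsf{block}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\rej}{\mathsf{rej}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\title{Sorting Networks for Testing Monotonicity\\ in Product Distributions}
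\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many queries and samples are needed to test whether $f:\bR^d\to\zo$ is monotone under an unknown product distribution. Harms \& Yoshida gave a tester with $\wO(d^{5/6})$ queries and $\wO(d^3)$ samples, and Black, Chakrabarty, \& Seshadhri later lowered the number of queries to $d^{1/2+o(1)}$. We improve both bounds. For constant $\epsilon$, we also determine the trade-off between the two resources for one-sided, non-adaptive testers, up to logarithmic factors. We obtain:
\begin{enumerate}
\item A one-sided, non-adaptive $\epsilon$-tester with $\wO(\sqrt d/\epsilon^2)$ queries and $\wO((d/\epsilon)^{2/3}+\sqrt d/\epsilon)$ samples;
\item For small constant $\epsilon$ and $m\geq\sqrt d\,\mathrm{polylog}(d)$ samples, a tight bound of $\widetilde\Theta(\sqrt d+(d/m)^{3/2})$ queries for one-sided, non-adaptive testers;
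\item A tight bound of $\widetilde\Theta(\sqrt d/\epsilon)$ on the sample complexity of arbitrary testers;
\item A black-box reduction from the hypergrid $[n]^d$ to the hypercube that loses only a factor $O(\log^2 n)$ in the distance to monotonicity. It is built from Batcher's sorting network.
\end{enumerate}
\end{abstract}

\section{Introduction}

A distribution-free property tester spends two resources. It makes queries to find out about the input function, and it draws samples to find out about the distribution under which distance is measured. For monotonicity of Boolean functions in $d$ dimensions, efficient testing is possible when the distribution is promised to be a product distribution, and one would like to know how much of each resource is then required.

Under the uniform distribution on the hypercube, samples are unnecessary and the query complexity is essentially known. Khot, Minzer, \& Safra \cite{KMS18} gave a tester with $\wO(\sqrt d/\epsilon^2)$ queries. One-sided, non-adaptive testers need $\Omega(\sqrt d)$ queries \cite{FLN+02}, and all testers need $d^{1/2-o(1)}$ \cite{CCC+25}. Less is known for unknown product distributions on $\bR^d$. The existing testers \cite{BCS20,HY22,BCS23b} use at least $d^3$ samples to replace $\bR^d$ with a hypergrid, and then run a hypergrid tester whose cost exceeds $\sqrt d$ by a super-polylogarithmic factor.

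This paper shows that $\wO(\sqrt d/\epsilon^2)$ queries suffice for every product distribution, together with a number of samples that is \emph{sublinear} in $d$. Lower bounds show that neither exponent of $d$ can be reduced by a one-sided, non-adaptive tester without increasing the other.

\paragraph*{Organization.}
Section~\ref{sec:results} states the results and compares them with earlier work, and Section~\ref{sec:techniques} outlines the proofs. Section~\ref{sec:networks} contains the reduction from hypergrids to hypercubes. Section~\ref{sec:testing} gives the testers and Section~\ref{sec:lower} the lower bounds. We analyze the testers under the uniform distribution on $[0,1]^d$, and Appendix~\ref{sec:general} transfers the analysis to all product distributions. Appendix~\ref{sec:glossary} defines the model.

\subsection{Results}\label{sec:results}

Table~\ref{table} summarizes the upper bounds. Throughout, $0<\epsilon\leq1/2$.

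\begin{table}[t]
\centering
\caption{One-sided, non-adaptive testers for unknown product distributions on $\bR^d$.}\label{table}
\smallskip
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l|l|l}
 & Queries & Samples\\\hline
\cite{BCS20} & $\wO(d^{5/6}/\epsilon^{4/3})$ & $d^7\cdot\mathrm{poly}(1/\epsilon)$\\
\cite{HY22} & $\wO(d^{5/6}/\epsilon^{4/3})$ & $\wO((d/\epsilon)^3)$\\
\cite{BCS23b} with \cite{HY22} & $d^{1/2+O(1/\log\log d)}/\epsilon^2$ & $\wO((d/\epsilon)^3)$\\\hline
Theorem~\ref{thm:main} & $\wO(\sqrt d/\epsilon^2)$ & $\wO((d/\epsilon)^{2/3}+\sqrt d/\epsilon)$\\
Theorem~\ref{thm:tradeoff}, fewest samples & $\wO(\sqrt d/\epsilon^2+d^{3/4}/\epsilon^{3/2})$ & $\wO(\sqrt d/\epsilon)$
\end{tabular}
\end{table}

\subsubsection{Testing Monotonicity}

Black, Chakrabarty, \& Seshadhri \cite{BCS20} gave the first $o(d)$-query tester on $\bR^d$. They showed that a random grid of side $O((d/\epsilon)^7)$ preserves the distance to monotonicity. Harms \& Yoshida \cite[Theorem~1.1]{HY22} reduced the number of samples to $\wO((d/\epsilon)^3)$ by their downsampling method. The hypergrid tester of \cite{BCS23b}, which makes $d^{1/2+O(1/\log\log d)}/\epsilon^2$ queries, can be used with either reduction. To our knowledge these are the best bounds to date; see also \cite{CFHS26}. Our main theorem improves both at once.

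\begin{restatable}{theorem}{thmmain}\label{thm:main}
Monotonicity of functions $\bR^d\to\zo$ has a one-sided, non-adaptive $\epsilon$-tester that is distribution-free under all product distributions and uses
\[
O\left(\frac{\sqrt d}{\epsilon^2}\log^8\frac d\epsilon\right)\text{ queries}
\qquad\text{and}\qquad
O\left(\Big(\frac d\epsilon\Big)^{2/3}+\frac{\sqrt d}{\epsilon}\log^4\frac d\epsilon\right)\text{ samples.}
\]
\end{restatable}

This is one point on a trade-off curve.

\begin{restatable}{theorem}{thmtradeoff}\label{thm:tradeoff}
There is a constant $C$ such that, for every $m\geq C\frac{\sqrt d}{\epsilon}\log^4\frac d\epsilon$, monotonicity of functions $\bR^d\to\zo$ has a one-sided, non-adaptive $\epsilon$-tester that is distribution-free under all product distributions, uses at most $m$ samples, and has query complexity
\[
O\left(\min\left\{\frac{\sqrt d}{\epsilon^2}\Big(1+\frac{d}{\epsilon m^{3/2}}\Big),\;
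\frac d\epsilon\Big(1+\frac d{\epsilon m}\Big)\right\}\cdot\log^8\frac d\epsilon\right).
\]
\end{restatable}

Since $\min\{\sqrt d/\epsilon^2,d/\epsilon\}\leq d^{5/6}/\epsilon^{4/3}$, the choice $m=\wO(d/\epsilon)$ matches or improves the query bound of \cite{HY22} for every $\epsilon$, up to logarithmic factors, with the cube root of the number of samples.

\subsubsection{Lower Bounds}

It was shown in \cite{BCS20} that a random grid of side $o(\sqrt d)$ need not preserve the distance to monotonicity. That is a limitation of one method, since a tester may also query points outside the grid spanned by its samples. We prove a bound for all testers. It shows that the threshold on $m$ in Theorem~\ref{thm:tradeoff} is optimal in both $d$ and $\epsilon$, up to logarithmic factors.

\begin{restatable}{theorem}{thmsamples}\label{thm:samples}
Let $\epsilon\leq1/12$. Every $\epsilon$-tester for monotonicity that is distribution-free under finitely supported product distributions on $\bR^d$ uses at least $\sqrt d/(8\epsilon)$ samples. This holds for adaptive, two-sided testers with any finite query complexity $q(d,\epsilon)$.
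\end{restatable}

The rest of the curve is also optimal for one-sided, non-adaptive testers.

\begin{restatable}{theorem}{thmlower}\label{thm:lower}
Let $\epsilon\leq1/25$ and $1\leq m\leq d$. Every one-sided, non-adaptive $\epsilon$-tester for monotonicity that is distribution-free under finitely supported product distributions on $\bR^d$ and uses at most $m$ samples makes at least $\frac1{18}(d/m)^{3/2}$ queries.
\end{restatable}

Combine this with Theorem~\ref{thm:tradeoff} and the $\Omega(\sqrt d)$ bound of \cite{FLN+02}. For small constant $\epsilon$ and every $m$ allowed in Theorem~\ref{thm:tradeoff}, the one-sided, non-adaptive query complexity is
\[
\widetilde\Theta\big(\sqrt d+(d/m)^{3/2}\big).
\]
In particular, such a tester needs $\widetilde\Omega(d^{2/3})$ samples in order to make $\wO(\sqrt d)$ queries. We do not know whether adaptivity or two-sided error allows a better trade-off, and we do not claim that the dependence of the query bounds on $\epsilon$ is optimal.

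\subsubsection{From Hypergrids to Hypercubes}

Sublinear testers for $[n]^d$ have mostly been obtained by proving new directed isoperimetric inequalities on the hypergrid \cite{BCS18,BCS23a,BCS23b}. Braverman, Khot, Kindler, \& Minzer \cite{BKKM23} instead reduced to the hypercube by an embedding, at a cost polynomial in $n$. Our reduction has polylogarithmic cost.

A matching $M$ on $[n]$ divides $[n]$ into pairs and singletons, so it divides $[n]^d$ into hypercubes of dimension at most $d$. For $F:[n]^d\to\zo$, let $\delta(F)$ be the distance of $F$ to monotonicity. Let $\delta_M(F)$ be the expected distance to monotonicity of the restriction of $F$ to the hypercube that contains a uniformly random point.

\begin{restatable}{theorem}{thmcubes}\label{thm:cubes}
Let $n=2^L$ and $D=L(L+1)/2$. There are explicit matchings $M_1,\dotsc,M_D$ on $[n]$ such that, for every $d$ and every $F:[n]^d\to\zo$,
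\[
\delta(F)\leq2\sum_{j=1}^D\delta_{M_j}(F).
\]
Within each $M_j$, all pairs have the same difference, which is a power of two.
\end{restatable}

This yields an $\wO(\sqrt d/\epsilon^2)$-query tester for all hypergrids (Corollary~\ref{cor:grid}).

\subsection{Techniques}\label{sec:techniques}

\paragraph*{Sorting networks.}
Sorting a function along one direction does not increase distances between functions, and it preserves monotonicity in the other directions. These facts go back to \cite{GGL+00,DGL+99}, and \cite{BCS23a} uses them with the recursion of merge sort. We apply them to single layers of a sorting network. The obstacle is that comparators in different directions do not commute, so running a network layer by layer in all $d$ directions is not guaranteed to sort. However, a set of inequalities between \emph{pairs} of positions in one direction does survive comparators in the other directions. It is therefore enough to have a network whose correctness can be proved with pairwise invariants alone. Batcher's odd-even merge sort \cite{Bat68} is such a network.

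\paragraph*{Walking between adjacent samples.}
The grid spanned by $o(d)$ samples need not preserve the distance to monotonicity (Remark~\ref{rem:grid}). So we use a fine grid only in the analysis, where it provides a well-spread family of violations at some length scale. The tester picks a random point made of sampled coordinates and moves a random subset of its coordinates up to the next sampled value. If the violations are shorter than the gaps between samples, each one is available only with probability about $m/d$ in the worst case. On the other hand, short steps barely change the distribution of the point, so the tester can move about $\sqrt{md}$ coordinates instead of $\sqrt d$. The two effects cancel at $m=d^{2/3}$. The analysis of the walk uses the directed Talagrand inequality and the notion of persistence from \cite{KMS18}.

\paragraph*{Reusing the sample.}
All walks share one sample, so we need their rejection probability to be large for most samples, and not just on average. We bound its variance in one dimension and then use the tensorization of maximal correlation \cite{Wit75}, which loses nothing in $d$.

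\paragraph*{Lower bounds.}
We start from the Centrist function of \cite{BCS20} and place its breakpoints at a random scale, which hides them from queries outside the sampled grid. For the trade-off we add decoy coordinates, and use the truncation and counting argument of \cite{FLN+02}.

\section{Sorting Networks}\label{sec:networks}

In this section we prove Theorem~\ref{thm:cubes} and a smoothed version of it. Write $v^{i\to a}$ for the point $v$ with its $i^{\mathrm{th}}$ coordinate replaced by $a$, and $\dist(F,G)$ for the fraction of points where $F$ and $G$ differ.

\begin{definition}[Respecting a Relation]
A string $z\in\zo^n$ \emph{respects} $R\subseteq[n]^2$ if $z_a\leq z_b$ for all $(a,b)\in R$. A function $F:[n]^d\to\zo$ \emph{respects $R$ in direction $i$} if each of its \emph{$i$-lines} $(F(v^{i\to a}))_{a\in[n]}$ respects $R$. Let $\delta_R(F)$ be the distance from $F$ to the set of functions that respect $R$ in every direction.
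\end{definition}

A \emph{matching} is a set of disjoint pairs $(a,b)$ with $a<b$. For a matching $M$ this definition agrees with the earlier definition of $\delta_M$, because each constraint lies within one hypercube. When $R$ is the usual order on $[n]$, we have $\delta_R=\delta$.

\begin{definition}[Comparator Layers]
For a matching $M$, the map $C_M:\zo^n\to\zo^n$ replaces $(z_a,z_b)$ with $(z_a\wedge z_b,z_a\vee z_b)$ for each $(a,b)\in M$. Write $R\xrightarrow{M}R'$ if $C_M$ maps every string that respects $R$ to a string that respects $R'$.
\end{definition}

The hypothesis of the next lemma concerns only strings, while its conclusion holds in every dimension.

\begin{lemma}\label{lem:network}
If $\emptyset=R_0\xrightarrow{M_1}R_1\xrightarrow{M_2}\dotsb\xrightarrow{M_s}R_s$, then every $F:[n]^d\to\zo$ satisfies
$\delta_{R_s}(F)\leq2\sum_{j=1}^s\delta_{M_j}(F)$.
\end{lemma}
\begin{proof}
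Let $C_{M,i}$ apply $C_M$ to every $i$-line of a function, and let $\sort_M=C_{M,d}\circ\dotsb\circ C_{M,1}$. By inspecting a single comparator, we see that $C_M$ preserves the entrywise order on strings, does not increase Hamming distances, and fixes the strings that respect $M$.

Suppose $G$ respects $R$ in direction $i'\neq i$, and let $(a,b)\in R$. The $i$-line of $G$ through $v^{i'\to a}$ is entrywise at most the $i$-line through $v^{i'\to b}$, and this remains true after $C_M$ is applied to both. So $C_{M,i}G$ also respects $R$ in direction $i'$.

Now suppose $R\xrightarrow MR'$ and $G$ respects $R$ in every direction. By induction on $i$, the function $C_{M,i}\dotsb C_{M,1}G$ respects $R'$ in directions $1,\dotsc,i$ and respects $R$ in the remaining directions. Hence, if $F_0=F$ and $F_j=\sort_{M_j}F_{j-1}$, then $F_j$ respects $R_j$ in every direction. It remains to bound $\dist(F,F_s)$.

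Let $G_j$ respect $M_j$ in every direction and satisfy $\dist(F,G_j)=\delta_{M_j}(F)$. The operator $\sort_{M_j}$ fixes $G_j$ and does not increase distances, so
\[
\dist(F,F_j)\leq\dist(F,G_j)+\dist(G_j,F_{j-1})\leq2\delta_{M_j}(F)+\dist(F,F_{j-1}).
\]
Summing over $j$ completes the proof.
\end{proof}

\thmcubes*
\begin{proof}
We describe Batcher's network together with pairwise invariants for it. For $N=2,4,\dotsc,n$ in turn, the network divides the string into consecutive windows of length $N$, whose halves are already sorted, and sorts all the windows in parallel using $\log N$ layers. This makes $D$ layers in total.

Fix a window. For a power of two $h\leq N/2$, cut it into blocks $B_0,\dotsc,B_{N/h-1}$ of length $h$. Put $B_t=\vec0$ for $t<0$ and $B_t=\vec1$ for $t\geq N/h$. Write $B\leq B'$ for the entrywise order, and $B\ll B'$ if every entry of $B$ is at most every entry of $B'$. The invariant $I_h$ is:
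\[
\text{for all $t$,}\qquad B_t\text{ is sorted},\qquad B_t\leq B_{t+1},\qquad B_t\ll B_{t+2}.
\]
The conditions that involve a padding block always hold, so $I_h$ says exactly that the string respects a certain relation. Note that the entrywise minimum and maximum of two sorted blocks are sorted.

The first layer takes $h=N/2$ and replaces $(B_0,B_1)$ with $(B_0\wedge B_1,B_0\vee B_1)$. If the halves were sorted, this establishes $I_{N/2}$.

Suppose $I_{2h}$ holds. In terms of the blocks of length $h$, it implies that every block is sorted and that, for all $t$,
\begin{equation}\label{eq:blocks}
B_{2t-1}\leq B_{2t+1},\qquad B_{2t}\leq B_{2t+2},\qquad B_{2t}\ll B_{2t+1},\qquad B_{2t-1}\ll B_{2t+2}.
\end{equation}
The next layer sets $B'_{2t-1}=B_{2t-1}\wedge B_{2t}$ and $B'_{2t}=B_{2t-1}\vee B_{2t}$ for all $t$. A comparison with a padding block changes nothing, so this layer is a matching inside the window, with all differences equal to $h$. The new blocks are sorted and $B'_{2t-1}\leq B'_{2t}$. The four relations in \eqref{eq:blocks} give $B'_{2t}\leq B'_{2t+1}$. The last two give both $B'_{2t-1}\ll B'_{2t+1}$ and $B'_{2t}\ll B'_{2t+2}$. So $I_h$ holds.

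Finally, $I_1$ says that the window is sorted. The layers therefore form a chain as in Lemma~\ref{lem:network}, ending with the usual order on $[n]$.
\end{proof}

A tester with few samples cannot find pairs of points at a prescribed distance in quantile. For that reason we spread each matching over many distances.

\begin{definition}[Smooth Matchings]
A random matching $M$ on $[n]$ is \emph{$h$-smooth} if all of its pairs $(a,b)$ satisfy $b-a\leq h$, and $\bP[(a,b)\in M]\leq2/h$ for every $(a,b)$.
\end{definition}

\begin{lemma}\label{lem:smooth}
Let $n=2^L$. There is a list $\mathcal M$ of at most $10L^2$ random matchings, each $h$-smooth for some power of two $h\leq n/2$, such that every $F:[n]^d\to\zo$ satisfies
$\delta(F)\leq8\sum_{M\in\mathcal M}\bE[\delta_M(F)]$.
\end{lemma}
\begin{proof}
Let $M$ be one of the $D\leq L^2$ matchings in Theorem~\ref{thm:cubes}, with common difference $h$. If $h\leq2$ then $M$ is $h$-smooth, and we put it in the list. Otherwise let $\ell=h/4$, and for $c\in\{0,\dotsc,4\}$ let
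\[
M^c=\{(a,a+h)\in M:\lfloor a/\ell\rfloor\equiv c\pmod5\}.
\]
These matchings act on disjoint positions. Lemma~\ref{lem:network}, applied with the relations $M^0\cup\dotsb\cup M^c$, gives $\delta_M(F)\leq2\sum_c\delta_{M^c}(F)$.

Fix $c$ and choose $r\in\{\ell,\dotsc,3\ell\}$ uniformly. If $a\in[t\ell,(t+1)\ell)$, then $a+r\in[(t+1)\ell,(t+4)\ell)$ and $a+h\in[(t+4)\ell,(t+5)\ell)$. So the triples $(a,a+r,a+h)$ with $(a,a+h)\in M^c$ are disjoint. Let $M'$ consist of the pairs $(a,a+r)$ and let $M''$ consist of the pairs $(a+r,a+h)$. Both matchings are $h$-smooth, because a pair determines $r$ and there are more than $h/2$ choices of $r$. Put both in the list.

If $z_a\leq z_{a+r}$ then $z_a\leq z_{a+r}\vee z_{a+h}$, so $\emptyset\xrightarrow{M'}M'\xrightarrow{M''}M^c$. By Lemma~\ref{lem:network}, $\delta_{M^c}(F)\leq2\delta_{M'}(F)+2\delta_{M''}(F)$ for every $r$. Take expectations and substitute into Theorem~\ref{thm:cubes}.
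\end{proof}

\section{Testing Monotonicity}\label{sec:testing}

Throughout this section, $n=2^L$ is the power of two with $4d/\epsilon\leq n<8d/\epsilon$, so $L=\Theta(\log(d/\epsilon))$. For $f:[0,1]^d\to\zo$, we write $\delta(f)$ for the distance to monotonicity under the uniform distribution.

\subsection{A Tester for the Hypergrid}

We begin with the query bound alone, which follows quickly from Theorem~\ref{thm:cubes}. For $i\in[d]$ and $j\in[n]$, choose $u_{i,j}\in(\frac{j-1}n,\frac jn)$ uniformly and independently. For $v\in[n]^d$ let $u(v)=(u_{1,v_1},\dotsc,u_{d,v_d})$ and $f^u(v)=f(u(v))$. The following lemma adapts the diagonal counting used in \cite{HY22}.

\begin{lemma}\label{lem:grid}
If $\delta(f)\geq\epsilon$, then $\bE_u[\delta(f^u)]\geq\epsilon/6$.
\end{lemma}
\begin{proof}
Let $\eta=\bE[\delta(f^u)]$. Let $g^u$ be a monotone function nearest to $f^u$, extended to $[n+1]^d$ by the value $1$. Let $\block(x)\in[n]^d$ have coordinates $\max\{1,\lceil nx_i\rceil\}$. Choose $x\in[0,1]^d$ uniformly and independently of $u$, and put $v=\block(x)$ and $v^+=v+\vec1$. The event $E=\{v^+\in[n]^d\}$ fails with probability at most $d/n$.

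The points $v$ and $v^+$ differ in every coordinate. So, given any $v$ for which $E$ holds, the pairs $(x,u(v^+))$ and $(u(v),u(v^+))$ have the same distribution. Therefore
\begin{align*}
\bP[E,\ f(x)\neq f^u(v^+)]&=\bP[E,\ f^u(v)\neq f^u(v^+)]\\
&\leq2\eta+\bP[E,\ g^u(v)\neq g^u(v^+)]\leq2\eta+d/n.
\end{align*}
The last step holds because $[n]^d$ is a union of at most $dn^{d-1}$ lines in direction $\vec1$, and $g^u$ changes value at most once on each. It follows that $\bP[f(x)\neq g^u(v^+)]\leq3\eta+2d/n$. For each fixed $u$, the function $x\mapsto g^u(\block(x)+\vec1)$ is monotone. Hence $\epsilon\leq3\eta+\epsilon/2$.
\end{proof}

\begin{corollary}\label{cor:grid}
For every $r$, monotonicity of functions $[r]^d\to\zo$ under the uniform distribution has a one-sided, non-adaptive $\epsilon$-tester with $\wO(\sqrt d/\epsilon^2)$ queries, independent of $r$.
\end{corollary}
\begin{proof}
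Compose the input with the map $x\mapsto(\max\{1,\lceil rx_i\rceil\})_i$ to get $f:[0,1]^d\to\zo$. If the input is monotone then so is $f$. If it is $\epsilon$-far, then $\delta(f)\geq\epsilon$ by Lemma~\ref{lem:quantile}.

Choose $u$, a uniformly random matching $M_j$ from Theorem~\ref{thm:cubes}, and the hypercube of $M_j$ containing a uniformly random point of $[n]^d$. When $\delta(f)\geq\epsilon$, the restriction of $f^u$ to this hypercube has expected distance at least $\eta=\epsilon/(12D)$. Let $J=\lceil\log(2/\eta)\rceil$. For some $s\in[J]$, the distance exceeds $2^{-s}$ with probability at least $2^s\eta/(4J)$.

We now use Levin's work investment strategy (see \cite{BRY14}). For each $s\in[J]$, draw $\lceil12J/(2^s\eta)\rceil$ independent restrictions. On each one, run the one-sided, non-adaptive tester of \cite{KMS18} with parameter $2^{-s}$, at a cost of $\wO(4^s\sqrt d)$ queries. Some run rejects with probability at least $1-e^{-2}$, and the total cost is $\wO(\sqrt d/\eta^2)$.
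\end{proof}

\subsection{Weighted Violations}

To save samples, we use the isoperimetric inequality behind the hypercube tester in place of the tester itself. An edge $v<v'$ of a hypercube is \emph{violated} by $F$ if $F(v)=1$ and $F(v')=0$. The following is Theorem~1.9 of \cite{KMS18}, with a logarithmic factor removed by Pallavoor, Raskhodnikova, \& Waingarten.

\begin{theorem}[\cite{KMS18,PRW22}]\label{thm:kms}
There is a constant $c_0\in(0,1]$ with the following property. Let $F:\zo^k\to\zo$, assign each violated edge to one of its endpoints, and let $\load(v)$ be the number of edges assigned to $v$. Then $\sum_v\sqrt{\load(v)}\geq c_0\delta(F)2^k$.
\end{theorem}

\begin{lemma}\label{lem:degrees}
Let $F:[n]^d\to\zo$ and let $M$ be a matching. For $\Delta=1,2,4,\dotsc,2^{\lceil\log d\rceil}$, there are sets $G_\Delta$ of violated edges in the hypercubes of $M$ such that $G_\Delta$ has maximum degree at most $\Delta$ and
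\[
\sum_\Delta\frac{|G_\Delta|}{\sqrt\Delta}\geq\frac{c_0}3\,\delta_M(F)\,n^d.
\]
\end{lemma}
\begin{proof}
Choose $G_1\subseteq G_2\subseteq G_4\subseteq\dotsb$, each maximal subject to its degree bound. The last set contains all the violated edges. Assign the edges of $G_1$ to endpoints arbitrarily. By maximality, each edge of $G_{2\Delta}\setminus G_\Delta$ has an endpoint of degree exactly $\Delta$ in $G_\Delta$; assign it to such an endpoint. There are at most $2|G_\Delta|/\Delta$ such vertices, and each receives at most $\Delta$ edges of $G_{2\Delta}\setminus G_\Delta$. The square root is subadditive, so
\[
\sum_v\sqrt{\load(v)}\leq|G_1|+\sum_\Delta\frac{2|G_\Delta|}{\sqrt\Delta}.
\]
Theorem~\ref{thm:kms}, summed over the hypercubes, bounds the left side below by $c_0\delta_M(F)n^d$.
\end{proof}

We average these graphs over the random grid and the random matching. From now on, let
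\[
\gamma=\frac{c_0\,\epsilon}{1440L^3}.
\]

\begin{lemma}\label{lem:weights}
Let $f:[0,1]^d\to\zo$ satisfy $\delta(f)\geq\epsilon$. There are a power of two $K\in[2,n]$, a number $\Delta\in[1,2d]$, and measurable functions $w_1,\dotsc,w_d:[0,1]^d\times[0,1]\to[0,2K]$ such that:
\begin{enumerate}
\item If $w_i(x,b)>0$, then $0<b-x_i\leq2/K$, $f(x)=1$, and $f(x^{i\to b})=0$;
\item For every $x$, $\ \sum_i\int w_i(x,b)\,db\leq\Delta$;
\item For every measurable $A\subseteq[0,1]^d$, $\ \sum_i\iint\mathbf1[x^{i\to b}\in A]\,w_i(x,b)\,db\,dx\leq\Delta\vol(A)$;
\item $\sum_i\iint w_i(x,b)\,db\,dx\geq\gamma\sqrt\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:smooth} and~\ref{lem:grid}, there is an $h$-smooth matching $M$, independent of $u$, with $\bE[\delta_M(f^u)]\geq\epsilon/(480L^2)$. Set $K=n/h$. For each of the finitely many values of $(f^u,M)$, fix sets $G_\Delta$ as in Lemma~\ref{lem:degrees}. There are at most $L$ values of $\Delta$, so one of them satisfies $\bE|G_\Delta|\geq\gamma\sqrt\Delta\,n^d$. Define measures on $[0,1]^d\times[0,1]$ by
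\[
W_i(B)=n^{-d}\,\bE\left|\{(v,j):(v,v^{i\to j})\in G_\Delta,\ (u(v),u_{i,j})\in B\}\right|,
\]
where each edge is written with its lower endpoint first.

An edge $(v,v^{i\to j})$ can belong to $G_\Delta$ only if $(v_i,j)\in M$. This event has probability at most $2/h$ and is independent of $u$. For $j>v_i$, the point $(u(v),u_{i,j})$ is uniform in a box of volume $n^{-d-1}$, and different pairs $(v,j)$ give disjoint boxes. Therefore
\[
W_i(B)\leq n^{-d}\cdot\frac2h\cdot n^{d+1}\vol(B)=2K\vol(B),
\]
so $W_i$ has a density $w_i\leq2K$.

Item 4 holds by the choice of $\Delta$. Item 1 holds almost everywhere, since the edges are violated and $0<u_{i,j}-u_{i,v_i}\leq(h+1)/n\leq2/K$. For any measurable $A$, the expected number of $v$ with $u(v)\in A$ is $n^d\vol(A)$, and each $v$ meets at most $\Delta$ edges of $G_\Delta$. Applied to upper endpoints, this gives item 3. Applied to lower endpoints, it gives item 2 almost everywhere. Set the $w_i$ to zero on the exceptional null sets.
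\end{proof}

\subsection{Walking Between Adjacent Samples}

The tester draws one sample and then repeats the following two-query experiment.

\begin{definition}[Trials and Frames]
Let $2\leq k\leq m$ be powers of two and let $\theta\in(0,1/2]$. Let $T$ be a list of $m$ points in $\bR^d$, divided into $m/k$ consecutive groups of size $k$. A \emph{$(k,\theta)$-trial} proceeds as follows.
\begin{enumerate}
\item Independently for each $i\in[d]$, choose a group and an index $j\in[k]$ uniformly. Let $t_{(1)}\leq\dotsb\leq t_{(k)}$ be the $i^{\mathrm{th}}$ coordinates of the points in that group. Set $x_i=t_{(j)}$ and $b_i=t_{(j+1)}$, where $t_{(k+1)}$ means $t_{(1)}$.
\item Put each $i\in[d]$ in a set $S$ independently with probability $\theta$. Set $y_i=\max\{x_i,b_i\}$ for $i\in S$, and $y_i=x_i$ otherwise.
\item Query $x$ and $y$, and reject if $f(x)>f(y)$.
\end{enumerate}
The \emph{frame} of the trial is $Z=(Z_1,\dotsc,Z_d)$, where $Z_i=(x_i,b_i)$.
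\end{definition}

In this subsection and the next, $T$ consists of independent uniform points of $[0,1]^d$, and probabilities include the choice of $T$. The pairs $Z_i$ are then independent. View $[0,1]$ as a circle, and call $(b-a)\bmod1$ the \emph{gap} of a pair $(a,b)$. By rotation invariance, $x_i$ is uniform and independent of the gap of $Z_i$. The gap has density
\[
\phi_k(g)=(k-1)(1-g)^{k-2}.
\]
Since $(1-2/k)^{k-2}\geq e^{-2}$ for $k>2$, and $\phi_2\equiv1$, we have
\begin{equation}\label{eq:density}
\phi_k(g)\geq k/15\qquad\text{for }0\leq g\leq2/k.
\end{equation}
Let $\rej$ be the probability that the trial rejects.

\begin{lemma}\label{lem:drift}
In a $(k,\theta)$-trial, $\bP[f(x)\neq f(y)]\leq2\,\rej+\theta\sqrt{d/k}$.
\end{lemma}
\begin{proof}
The value $\max\{x_i,b_i\}$ is a uniformly random entry of the list $t_{(2)},\dotsc,t_{(k)},t_{(k)}$. So the $y_i$ are independent, with density $1+\theta(t^{k-1}-(1-t)^{k-1})$. The $\chi^2$-divergence of this density from uniform is at most $2\theta^2/(2k-1)\leq2\theta^2/k$. Hence the Kullback--Leibler divergence of $y$ from uniform is at most $2d\theta^2/k$, and Pinsker's inequality gives $\bE[f(y)]-\bE[f(x)]\leq\theta\sqrt{d/k}$. Finally, $\bP[f(x)\neq f(y)]=2\,\rej+\bE[f(y)]-\bE[f(x)]$.
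\end{proof}

The next lemma shows that some trial rejects with probability $\Omega(\tau)$, where
\[
\tau=\max\left\{\frac{\gamma^2}{\sqrt d}\min\Big\{1,\frac{m^{3/2}}n\Big\},\ \frac\gamma d\min\Big\{1,\frac mn\Big\}\right\}.
\]
It also shows that this probability does not come from a very small set of frames.

\begin{lemma}\label{lem:trial}
Suppose $\delta(f)\geq\epsilon$ and $m\geq n/\sqrt d$ is a power of two. There are powers of two $k\in[2,\min\{m,n\}]$ and $\theta\in[\frac1{64d},\frac12]$, a number $\kappa>0$, and a function $\Phi$ from frames to $[0,\kappa]$, such that a $(k,\theta)$-trial with frame $Z$ rejects with probability at least $\Phi(Z)$, and
\[
\bE[\Phi(Z)]=\Omega(\tau),\qquad\qquad\frac{\bE[\Phi(Z)]}\kappa=\Omega\Big(\frac\gamma{\sqrt d}\Big).
\]
\end{lemma}
\begin{proof}
Take $K$, $\Delta$, and $w_i$ from Lemma~\ref{lem:weights}, and set
\[
k=\min\{m,K\},\qquad p=\frac k{30K},\qquad\sigma=\frac\gamma{\sqrt\Delta}\geq\frac\gamma{\sqrt{2d}}.
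\]
Considering the cases $k=K$ and $k=m$ separately, we have
\begin{equation}\label{eq:p}
30p\geq\min\{1,m/n\}\geq1/\sqrt d,\qquad30p\sqrt k\geq\min\{1,m^{3/2}/n\}.
\end{equation}
Let $\theta$ be the power of two in $(\theta^*/2,\theta^*]$, where
\[
\theta^*=\frac1{32}\max\left\{\frac1d,\ \min\Big\{\frac1{1+p\Delta},\ \sigma\sqrt{k/d}\Big\}\right\}.
\]
Then $\theta$ is in the required range and $\theta p\Delta\leq1/8$.

If $\rej>\sigma/64$, let $\Phi(Z)$ be the rejection probability given $Z$, and let $\kappa=1$. Both conclusions hold because $\tau\leq\gamma/\sqrt d$. So assume $\rej\leq\sigma/64$.

\emph{Persistent points.} Call $z\in[0,1]^d$ \emph{persistent} if $\bP[f(y)\neq f(x)\mid x=z]\leq1/8$. If $\theta\leq1/(32d)$, then every point is persistent, since $S$ is empty with probability at least $31/32$. Otherwise $\theta\sqrt{d/k}\leq\sigma/32$. In that case Lemma~\ref{lem:drift} and Markov's inequality show that the non-persistent points have volume at most $\sigma/2$. In both cases, items 3 and 4 of Lemma~\ref{lem:weights} give
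\begin{equation}\label{eq:persistent}
\sum_i\iint\mathbf1[x^{i\to b}\text{ is persistent}]\,w_i(x,b)\,db\,dx\geq\frac{\sigma\Delta}2.
\end{equation}

\emph{Marks.} Given $Z$, mark each coordinate $i$ with probability $p\,w_i(x,b_i)/\phi_k(b_i-x_i)$, independently of the other coordinates and of $S$. This probability is taken to be $0$ when $w_i(x,b_i)=0$. It is at most $1$ by item 1 and \eqref{eq:density}, because $p\,w_i\leq k/15$ and $2/K\leq2/k$. Given $x$ alone, the triples $(b_i,\mathbf1[i\in S],\mathbf1[i\text{ is marked}])$ are independent, and $i$ is marked with probability $p\int w_i(x,b)\,db$. By item 2, these probabilities sum to at most $p\Delta$.

Let $A_i$ be the event that $i$ is the only marked coordinate in $S$, at most $1+8p\Delta$ coordinates are marked, and the trial rejects. These events are disjoint. Define
\[
\Phi(Z)=\sum_i\bP[A_i\mid Z],\qquad\kappa=\theta(1+8p\Delta).
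\]
Then $\Phi(Z)$ is at most the rejection probability given $Z$. Also $\Phi\leq\kappa$, since $S$ is independent of the frame and the marks.

\emph{The expectation of $\Phi$.} Condition on $x$, on $b_i$, and on the event that $i$ is marked and belongs to $S$. Suppose that $z=x^{i\to b_i}$ is persistent. By item 1, $f(x)=1$ and $f(z)=0$. The event $A_i$ can fail in three ways:
\begin{itemize}
\item Another marked coordinate is in $S$. This has probability at most $\theta p\Delta\leq1/8$.
\item More than $8p\Delta$ other coordinates are marked. This has probability at most $1/8$.
\item $f(y)=1$. The point $y$ is distributed as the endpoint of a trial that starts at $z$, conditioned on $i\notin S$. So this has probability at most $\frac1{8(1-\theta)}\leq1/4$.
\end{itemize}
Thus $A_i$ has conditional probability at least $1/2$. Integrating and using \eqref{eq:persistent}, we get
\[
\bE[\Phi]\geq\theta p\sigma\Delta/4.
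\]
Since $\sigma\Delta\geq\gamma$, the first part of \eqref{eq:p} gives
\[
\frac{p\sigma\Delta}{1+p\Delta}\geq\frac12\min\{\sigma,p\gamma\}=\Omega\Big(\frac\gamma{\sqrt d}\Big).
\]
This proves the bound on $\bE[\Phi]/\kappa$. Substituting the value of $\theta$, and using the last display and $\sigma^2\Delta=\gamma^2$, we also get
\[
\bE[\Phi]=\Omega\left(\max\left\{\frac{p\gamma}d,\ \min\Big\{\frac\gamma{\sqrt d},\ \frac{p\sqrt k\,\gamma^2}{\sqrt d}\Big\}\right\}\right),
\]
which is $\Omega(\tau)$ by \eqref{eq:p}.
\end{proof}

\subsection{Reusing the Sample}

The following variance bound does not depend on the dimension.

\begin{lemma}\label{lem:variance}
Every bounded measurable function $\Phi$ of the frame satisfies
\[
\Var\big(\bE[\Phi(Z)\mid T]\big)\leq O\Big(\frac{\log m}m\Big)\cdot\bE[\Phi(Z)^2].
\]
\end{lemma}
\begin{proof}
\emph{One dimension.} Let $\psi$ be a square-integrable function of $Z_1$, and write $\|\psi\|^2=\bE[\psi(Z_1)^2]$. Let $t_1,\dotsc,t_k$ be independent uniform points on the circle, and let $t_j^-$ and $t_j^+$ be the predecessor and successor of $t_j$ among them. Both $(t_j^-,t_j)$ and $(t_j,t_j^+)$ are distributed as $Z_1$. Put $Y(\psi)=\sum_j\psi(t_j,t_j^+)$. We claim that
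\begin{equation}\label{eq:onedim}
\Var(Y(\psi))=O(k\log k)\,\|\psi\|^2.
\end{equation}
For $k<8$ this follows from Cauchy--Schwarz. For $k\geq8$, let $g_0=(\ln k)/(k-2)\leq1/2$. Write $\psi=\psi_1+\psi_2$, where $\psi_1$ is supported on pairs with gap at most $g_0$ and $\psi_2$ on the other pairs. It is enough to prove \eqref{eq:onedim} for each part.

Deleting the point $t_j$ changes $Y(\psi_1)$ by $\psi_1(t_j^-,t_j^+)-\psi_1(t_j^-,t_j)-\psi_1(t_j,t_j^+)$. The pair $(t_j^-,t_j^+)$ has a rotation-invariant distribution, and its gap has density $(k-1)(k-2)g(1-g)^{k-3}$. For $g\leq g_0$ this is at most $2\ln k\cdot\phi_k(g)$. The Efron--Stein inequality bounds the variance by the sum over $j$ of the expected squared changes, so
\[
\Var(Y(\psi_1))\leq3k(2+2\ln k)\|\psi_1\|^2.
\]

Let $N$ be the number of pairs $(t_j,t_j^+)$ with gap greater than $g_0$. Given $(t_j,t_j^+)$, the other $k-2$ points are independent and uniform on the complementary arc. So each of the other $k-1$ gaps exceeds $g_0$ with probability at most $(1-g_0)^{k-2}\leq1/k$, and $\bE[N\mid t_j,t_j^+]\leq2$. By Cauchy--Schwarz,
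\[
\bE[Y(\psi_2)^2]\leq\sum_j\bE\left[N\,\psi_2(t_j,t_j^+)^2\right]\leq2k\|\psi_2\|^2.
\]
This proves \eqref{eq:onedim}.

Let $T_i$ be the list of $i^{\mathrm{th}}$ coordinates of $T$, and define the operator $P$ by $P\psi=\bE[\psi(Z_1)\mid T_1]$. Then $P\psi$ is the average of $m/k$ independent copies of $Y(\psi)/k$. So $P$ maps mean-zero functions to mean-zero functions, with squared operator norm $\lambda=O((\log m)/m)$ on that subspace. Also $\lambda\leq1$, because $P$ is a conditional expectation.

\emph{Tensorization} \cite{Wit75}. The pairs $(T_i,Z_i)$ are independent and identically distributed. Take the orthogonal decomposition $\Phi=\sum_{A\subseteq[d]}\Phi_A$, where $\Phi_A$ depends only on $(Z_i)_{i\in A}$ and has mean zero in each of these arguments. Then $\bE[\Phi_A\mid T]=P^{\otimes A}\Phi_A$ depends only on $(T_i)_{i\in A}$ and has mean zero in each of them. These functions are therefore orthogonal, and
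\[
\Var(\bE[\Phi\mid T])=\sum_{A\neq\emptyset}\|P^{\otimes A}\Phi_A\|^2\leq\sum_{A\neq\emptyset}\lambda^{|A|}\|\Phi_A\|^2\leq\lambda\,\bE[\Phi^2].\qedhere
\]
\end{proof}

\subsection{A Tester for Product Distributions}

\thmtradeoff*
\begin{proof}
Round $m$ down to a power of two. For large enough $C$, we still have $m\geq n/\sqrt d$. Let $C'$ be a large constant. The tester is as follows.
\begin{enumerate}
\item Draw a list $T$ of $m$ samples.
\item For all powers of two $k\in[2,\min\{m,n\}]$ and $\theta\in[\frac1{64d},\frac12]$, run $\lceil C'/\tau\rceil$ independent $(k,\theta)$-trials on $T$. Reject if any trial rejects.
\end{enumerate}
The tester is non-adaptive. It never rejects a monotone function, because $x\leq y$ in every trial. It makes $O(L^2/\tau)$ queries, which is within the stated bound since $\gamma=\Theta(\epsilon/L^3)$ and $n=\Theta(d/\epsilon)$.

Suppose that $f$ is $\epsilon$-far from monotone. By Corollary~\ref{cor:transfer}, we may assume that the distribution is uniform on $[0,1]^d$. Take $k,\theta,\Phi,\kappa$ from Lemma~\ref{lem:trial}. Given $T$, each $(k,\theta)$-trial rejects independently with probability at least $\bE[\Phi\mid T]$. We have $\bE[\Phi^2]\leq\kappa\,\bE[\Phi]$, so Lemma~\ref{lem:variance} and Chebyshev's inequality give
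\[
\bP\Big[\bE[\Phi\mid T]<\tfrac12\bE[\Phi]\Big]\leq O\Big(\frac{\log m}m\Big)\cdot\frac\kappa{\bE[\Phi]}=O\Big(\frac{\log m}m\cdot\frac{\sqrt d\,L^3}\epsilon\Big).
\]
This is at most $1/6$ when $C$ is large enough. For all other $T$, each of these trials rejects with probability $\Omega(\tau)$. When $C'$ is large enough, the probability that they all accept is then at most $1/6$.
\end{proof}

\thmmain*
\begin{proof}
Apply Theorem~\ref{thm:tradeoff} with $m=\big\lceil(d/\epsilon)^{2/3}+C\frac{\sqrt d}\epsilon\log^4\frac d\epsilon\big\rceil$, so that $d/(\epsilon m^{3/2})\leq1$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

Both lower bounds use a one-dimensional violation that the tester cannot find unless it samples both endpoints. We may assume that the tester draws exactly $m$ samples before making its at most $q$ queries. Let $J$ be a large integer, which will tend to infinity while $d,m,q$ stay fixed.

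\begin{definition}[Gadgets]
A \emph{gadget} is obtained by choosing $j\in[J]$ and $b\in\{2^J+1,\dotsc,2^{J+1}\}$ uniformly and independently, and setting $s=b-2^j$ and $t=b+2^j$. Its function $g:\bR\to\zo$ is the indicator of $[s,b]\cup(t,\infty)$. Thus $0<s<t$, and $g(0)=0$, $g(s)=1$, $g(t)=0$.
\end{definition}

\begin{lemma}\label{lem:hiding}
For every function $\zeta:\bR\to\bR$, we have $\bP[\zeta(s)\in(b,t]]\leq4/J$ and $\bP[\zeta(t)\in[s,b]]\leq4/J$.
\end{lemma}
\begin{proof}
There are $J2^J$ equally likely gadgets, and each of $s,t$ takes at most $2^{J+1}$ values. For fixed $s$, a real number lies in $(b,t]=(s+2^j,s+2^{j+1}]$ for at most one $j$. For fixed $t$, it lies in $[s,b]=[t-2^{j+1},t-2^j]$ for at most two $j$.
\end{proof}

Give each coordinate $i$ an independent gadget $(s_i,b_i,t_i,g_i)$. Coordinate $i$ has \emph{weight} $\alpha$ if $\mu_i$ puts mass $\alpha$ on each of $s_i,t_i$ and the remaining mass on $0$. The \emph{pattern} of a sample is the matrix in $\{0,\mathsf s,\mathsf t\}^{m\times d}$ that records which of the three points occurs in each entry. It is independent of the gadgets. A coordinate is \emph{exposed} if its column has at least two nonzero entries. We write $e_i$ for the $i^{\mathrm{th}}$ standard basis vector.

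\subsection{Sample Complexity}

\thmsamples*
\begin{proof}
Give every coordinate weight $\alpha=3\epsilon/d$, and let $f(x)=\bigvee_ig_i(x_i)$. The pairs $(s_ie_i,t_ie_i)$ are disjoint violations, and each of their endpoints has mass $\alpha(1-2\alpha)^{d-1}\geq\alpha/2$. So $f$ has distance at least $3\epsilon/2$ from monotone under $\mu$.

We couple $(f,\mu)$ with a monotone instance $(f',\mu')$ that has the same gadgets. Let $c_i\in\{\mathsf s,\mathsf t\}$ be the first nonzero symbol in column $i$ of the pattern, or a fair coin if there is none. The $c_i$ are uniform, independent, and independent of the positions of the nonzero entries.
\begin{itemize}
\item If $c_i=\mathsf s$, let $z_i=s_i$ and let $g'_i$ be the indicator of $[s_i,\infty)$. It differs from $g_i$ only on $(b_i,t_i]$.
\item If $c_i=\mathsf t$, let $z_i=t_i$ and let $g'_i$ be the indicator of $(t_i,\infty)$. It differs from $g_i$ only on $[s_i,b_i]$.
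\end{itemize}
Let $\mu'_i$ put mass $2\alpha$ on $z_i$ and the rest on $0$, and let $f'(x)=\bigvee_ig'_i(x_i)$, which is monotone. Replacing each nonzero entry of column $i$ by $z_i$, for every $i$, turns the sample from $\mu$ into a sample from $\mu'$. The two samples are equal unless some coordinate is exposed. This has probability at most $d\binom m2(2\alpha)^2\leq18m^2\epsilon^2/d$.

Fix the pattern, the $c_i$, and the coins of the tester. Given the sample from $\mu'$, the tester is a decision tree with fewer than $2^q$ query nodes, indexed by the preceding answers. Fix a node, a coordinate $i$, and all the gadgets except the $i^{\mathrm{th}}$. The $i^{\mathrm{th}}$ coordinate of the query at this node is then a function of $z_i$ alone. By Lemma~\ref{lem:hiding}, $g_i$ and $g'_i$ disagree on it with probability at most $4/J$. So $f$ and $f'$ agree on the whole tree, except with probability $4d2^q/J$.

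The acceptance probabilities of the two instances differ by at least $1/3$. Therefore $1/3\leq18m^2\epsilon^2/d+4d2^q/J$. Letting $J\to\infty$ gives $m\geq\sqrt{d/54}/\epsilon\geq\sqrt d/(8\epsilon)$.
\end{proof}

\begin{remark}\label{rem:grid}
Restrict this function $f$ to the grid spanned by $m$ samples, with the product of the empirical marginals. It becomes monotone if we set it to $1$ at every point that has $x_i=t_i$ in some coordinate where $s_i$ was also sampled. So its expected distance to monotonicity is at most $dm\alpha^2=9m\epsilon^2/d$. A random grid therefore needs side $\Omega(d/\epsilon)$ to preserve the distance up to a constant factor.
\end{remark}

\subsection{Trading Samples for Queries}

\thmlower*
\begin{proof}
Let $\alpha=1/(4d)$, $\beta=1/(4m)$, and $\rho=\sqrt{d/m}\geq1$. Independently make each coordinate \emph{light}, with weight $\alpha$, or \emph{heavy}, with weight $\beta$, each with probability $1/2$. Let $N(x)=|\{i\in[d]:x_i>b_i\}|$, and let $N_0$ be $\beta$ times the number of heavy coordinates. Define
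\[
f(x)=\begin{cases}
0&\text{if }N(x)<N_0-\rho,\\
1&\text{if }N(x)>N_0+\rho+1,\\
\bigvee_{i\text{ light}}g_i(x_i)&\text{otherwise.}
\end{cases}
\]

\emph{Distance.} Under $\mu$, the contribution of the heavy coordinates to $N$ has mean $N_0$ and variance at most $d\beta=\rho^2/4$. So it is within $\rho$ of $N_0$ with probability at least $3/4$. Take any such setting of the heavy coordinates and any light $i$. Setting the light coordinates to $s_ie_i$ and to $t_ie_i$ gives a violation, and these violations are disjoint. Each of the two light settings has mass at least $\alpha(1-2\alpha d)=\alpha/2$. With probability at least $1/2$ there are at least $d/2$ light coordinates, and then the distance is at least $\frac34\cdot\frac d2\cdot\frac\alpha2=\frac3{64}>\epsilon$. Overall, the tester rejects with probability at least $1/3$.

\emph{What the tester must find.} If the answers contain no violation, they are consistent with the indicator of a finite union of upward orthants with rational corners. These functions are monotone and there are countably many of them. So, almost surely, a one-sided tester rejects only if it has queried points $x\leq y$ with $f(x)=1$ and $f(y)=0$. Since $N(x)\leq N(y)$, both points fall in the third case of the definition of $f$. Write $\chi(x)=(\mathbf1[x_i>b_i])_{i\in[d]}$. It follows that:
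\begin{enumerate}
\item $\chi(x)$ and $\chi(y)$ differ in at most $2\rho+1\leq3\rho$ coordinates; and
\item some light coordinate $i$ has $x_i\in[s_i,b_i]$ and $y_i\in(b_i,t_i]$.
\end{enumerate}

\emph{Unexposed coordinates.} Fix the weights, the pattern, the coins, and all the gadgets except that of an unexposed coordinate $i$. The queries are then functions of $s_i$ alone or of $t_i$ alone. By Lemma~\ref{lem:hiding}, they hit both intervals in item 2 with probability at most $4q/J$. The unexposed coordinates therefore contribute at most $4dq/J$ to the rejection probability.

\emph{Exposed coordinates.} Now fix the gadgets, the pattern, and the coins, but not the weights. This determines the queries, because the tester is non-adaptive. Join two queries by an edge if their $\chi$-vectors differ in at most $3\rho$ coordinates, and take a spanning forest of this graph. Let $I$ be the set of coordinates in which $\chi$ changes along some edge of the forest, so $|I|\leq3\rho q$. Any $x,y$ as in item 1 are connected in the forest, so the coordinate in item 2 belongs to $I$.

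The conditional probability that $i$ is light depends only on column $i$ of the pattern. If this column has $r\geq2$ nonzero entries, that probability is at most the likelihood ratio
\[
\Big(\frac\alpha\beta\Big)^r\Big(\frac{1-2\alpha}{1-2\beta}\Big)^{m-r}\leq\Big(\frac md\Big)^2\Big(1-\frac1{2m}\Big)^{-m}\leq\frac2{\rho^4}.
\]
So $I$ contains an exposed light coordinate with probability at most $6q/\rho^3$.

Altogether, $1/3\leq6q/\rho^3+4dq/J$. Letting $J\to\infty$ gives $q\geq\rho^3/18$.
\end{proof}

\appendix

\section{General Product Distributions}\label{sec:general}

Let $\mu=\mu_1\times\dotsb\times\mu_d$, where the $\mu_i$ are arbitrary Borel probability measures on $\bR$. For $t\in(0,1)$, let $Q_i(t)=\inf\{z:\mu_i(-\infty,z]\geq t\}$. This function is nondecreasing and maps the uniform distribution to $\mu_i$. Let $Q(x)=(Q_1(x_1),\dotsc,Q_d(x_d))$. For $f:\bR^d\to\zo$, regard $f\circ Q$ as a function on $[0,1]^d$ by defining it to be $0$ on the boundary, which has volume zero.

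\begin{lemma}\label{lem:quantile}
The distance of $f$ to monotonicity under $\mu$ is at most $\delta(f\circ Q)$.
\end{lemma}
\begin{proof}
We break ties with extra randomness, as in the augmented samples of \cite{HY22}. For $\xi\in[0,1]^d$, define the order-preserving map $U_\xi:\bR^d\to[0,1]^d$ by
\[
U_\xi(z)_i=\mu_i(-\infty,z_i)+\xi_i\,\mu_i\{z_i\}.
\]
This is the distributional transform \cite{Rus09}: if $z\sim\mu$ and $\xi$ is uniform and independent of $z$, then $U_\xi(z)$ is uniform and $Q(U_\xi(z))=z$ almost surely. For any monotone $g:[0,1]^d\to\zo$, every function $g\circ U_\xi$ is monotone, and
\[
\bE_\xi\,\bP_{z\sim\mu}[f(z)\neq g(U_\xi(z))]=\bP_{x\sim[0,1]^d}[f(Q(x))\neq g(x)].\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:transfer}
The tester of Theorem~\ref{thm:tradeoff} has the same rejection probability on $f$ under $\mu$ as on $f\circ Q$ under the uniform distribution. If $f$ is $\epsilon$-far from monotone under $\mu$, then $f\circ Q$ is $\epsilon$-far from monotone under the uniform distribution.
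\end{corollary}
\begin{proof}
Generate the sample from $\mu$ as $Q(T)$, where $T$ is uniform. Each $Q_i$ commutes with order statistics and with maxima. So a trial that queries $x,y$ on the sample $T$ queries $Q(x),Q(y)$ on the sample $Q(T)$, when it uses the same coins. The second statement is Lemma~\ref{lem:quantile}.
\end{proof}

\section{Glossary}\label{sec:glossary}

We write $\log$ for the base-2 logarithm. The notations $\wO,\widetilde\Omega,\widetilde\Theta$ hide factors polylogarithmic in $d/\epsilon$. Functions on $\bR^d$ are Borel measurable. We write $x\leq y$ if $x_i\leq y_i$ for all $i$. A \textbf{violation} is a pair $x\leq y$ with $f(x)>f(y)$, and $f$ is \textbf{monotone} if it has no violation. The \textbf{distance to monotonicity} under $\mu$ is the infimum of $\bP_{x\sim\mu}[f(x)\neq g(x)]$ over monotone $g$, and $f$ is \textbf{$\epsilon$-far} if this distance exceeds $\epsilon$.

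\paragraph*{Property Testing.}
We use the query model of \cite{HY22}. A tester is given $d$ and $\epsilon$. It may draw independent unlabelled \textbf{samples} from $\mu$, and it may \textbf{query} $f$ at any point of $\bR^d$. Its sample and query complexities are worst-case bounds depending only on $d$ and $\epsilon$. It is an \textbf{$\epsilon$-tester} that is \textbf{distribution-free} under a class of distributions if, for every $\mu$ in the class, it accepts monotone functions and rejects $\epsilon$-far functions, each with probability at least $2/3$. It is \textbf{one-sided} if it accepts monotone functions with probability $1$. It is \textbf{non-adaptive} if its queries depend only on its samples and its coins.

\end{document}
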